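\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\oo{\mathfrak{o}}
\def\Oo{\mathcal{O}}
\def\GL{\mathbf{GL}}
\def\SL{\mathbf{SL}}
\def\Mat{\mathrm{Mat}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Restriction of smooth representations to lattices]
{On the restriction of smooth representations to lattices in special linear groups}
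\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in $\SL_n(F)$, where $n\geq 3$ and $F$ is a non-archimedean local field, and let $\pi$ be an irreducible smooth representation of $\GL_n(F)$ whose wave front orbit has rank $r$. We show that $\pi$ has infinite length over $\C[\Gamma]$ if $r>n/2$, while any two non-zero $\C[\Gamma]$-submodules of $\pi$ meet non-trivially if $r<\lfloor n/2\rfloor$. For congruence lattices arising from division algebras and $r\leq n/20$, we show that $\pi$ is a simple $\C[\Gamma]$-module. Thus an infinite-dimensional smooth representation can remain algebraically irreducible on a discrete subgroup.
\end{abstract}
\maketitle

\section{Introduction}

Let $G=\GL_n(F)$ and $\bar G=\SL_n(F)$, where $n\geq 3$ and $F$ is a non-archimedean local field of any characteristic, and let $\Gamma$ be a lattice in $\bar G$. Given an irreducible smooth complex representation $\pi$ of $G$, we may regard $\pi$ as a module over the group algebra $\C[\Gamma]$ and ask whether it is simple. No topology is involved: the question is whether every vector is a \emph{finite} linear combination of the $\Gamma$-translates of any given non-zero vector.

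For unitary representations and closed subspaces, the corresponding question is well understood. Cowling and Steger \cite{CS91} showed that an irreducible unitary representation of a simple real Lie group with finite centre remains irreducible on every lattice, unless it is square-integrable. For finite general linear groups, irreducible restrictions were classified by Kleshchev and Tiep \cite{KT10}. In the smooth setting, a Mackey decomposition shows at once that supercuspidal representations become reducible on $\Gamma$. This leaves two questions. Does the theorem of Cowling and Steger hold algebraically, say for a principal series in general position? And can an infinite-dimensional smooth representation \emph{ever} be irreducible on a lattice?

In this paper, we answer the first question negatively and the second positively. The relevant invariant is the \emph{rank} $r(\pi)$ of a matrix in the largest nilpotent orbit occurring in the local character expansion of $\pi$ (see section \ref{sec:rank}). It is $0$ for characters, $1$ for the infinite-dimensional representations realized on line bundles over projective space, and $n-1$ for generic representations. The behaviour of $\pi|_\Gamma$ changes at rank $n/2$.

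\begin{maintheorem}
Let $\Gamma$ be any lattice in $\bar G$, and let $\pi$ be an irreducible smooth representation of $G$.
\begin{enumerate}[(i)]
\item If $r(\pi)>n/2$, then $\pi|_\Gamma$ has infinite length. For some subgroup $\Gamma'$ of finite index in $\Gamma$, it contains a free $\C[\Gamma']$-module of rank two.
\item If $r(\pi)<\lfloor n/2\rfloor$, then any two non-zero $\Gamma$-submodules of $\pi$ have non-zero intersection.
\end{enumerate}
\end{maintheorem}

Part (i) applies to every generic representation, and so to every tempered representation and every irreducible principal series. Part (ii) applies to $\Gamma'$ as well as to $\Gamma$, so the two conclusions exclude one another. The only rank not covered is $\lfloor n/2\rfloor$.

The proof of (ii) is quantitative. Combined with known results on automorphic spectra, it gives irreducibility. The lattices in the next statement are defined in section \ref{sec:cong}; they are cocompact, and exist for every $F$ and $n$.

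\begin{maintheorem}
Let $\Gamma\subset\bar G$ be a congruence lattice of division type. Then every irreducible smooth representation $\pi$ of $G$ with $r(\pi)\leq n/20$ is a simple $\C[\Gamma]$-module.
\end{maintheorem}

We know of no earlier example of an infinite-dimensional smooth representation of a simple $p$-adic group which is irreducible on a discrete subgroup. As an application, if $n\geq 20$ then the $\Gamma$-translates of the characteristic function of any non-empty proper compact open subset of projective space span all locally constant functions. This is a linear counterpart of factor theorems for lattices such as that of Dani \cite{Dan84}, which concern invariant subalgebras of functions on a flag variety.

Some hypothesis on the spectrum of $\Gamma$ is unavoidable: a representation occurring in $L^2(\Gamma\backslash\bar G)$ carries a $\Gamma$-invariant linear form, namely evaluation at the identity. On the other hand, the constant $20$ comes from our method, and we do not decide irreducibility throughout the range $n/20<r(\pi)\leq n/2$.

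\section{Notation}

We write $\oo$ for the valuation ring of $F$, $\varpi$ for a uniformizer and $q$ for the order of the residue field. Fix a character $\psi$ of $F$ which is trivial on $\oo$ and non-trivial on $\varpi^{-1}\oo$. Put $M=\Mat_n(\oo)$, $K=\GL_n(\oo)$, and $K_m=1+\varpi^mM$ for $m\geq1$.

Except on $L^2$-spaces, representations of $G$ are smooth and complex. We write $\times$ for normalized parabolic induction, $\nu=|\det|$, and $\Xi$ for Harish-Chandra's spherical function on $G$.

For a lattice $\Gamma\subset\bar G$, we give $X=\Gamma\backslash\bar G$ its invariant probability measure, and write $L^2_0(X)$ for the space of functions of mean zero. Constants implied by $\ll$ may depend on everything except the integer $R$ introduced in section \ref{sec:support}.

\section{The rank of a representation}\label{sec:rank}

We first collect the properties of rank which we will use. The idea of measuring a representation by the characters of an abelian unipotent radical is due to Howe \cite{How82}; see \cite{Sca90} for unitary representations of $\GL_n$.

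\subsection{Multisegments}

By \cite{Zel80}, each irreducible representation $\pi$ of $G$ is of the form $\langle\Delta_1,\dots,\Delta_t\rangle$ for a unique multiset of segments of supercuspidal representations. It is a subquotient of $\langle\Delta_1\rangle\times\dots\times\langle\Delta_t\rangle$, with the factors in any order. If $\Delta$ consists of characters of $F^\times$, then $\langle\Delta\rangle$ is one-dimensional.

\begin{definition}
The \emph{rank} of $\pi$ is $r(\pi)=n-\ell$, where $\ell$ is the largest number of terms in any $\Delta_i$. For $0\leq r<n/2$, a representation of $G$ is \emph{$r$-small} if it is a subquotient of $(\chi\circ\det)\times\sigma$, where $\chi\circ\det$ is a character of $\GL_{n-r}(F)$ and $\sigma$ is a representation of $\GL_r(F)$ of finite length.
\end{definition}

\begin{lemma}\label{lem:small}
An irreducible representation $\pi$ with $r(\pi)<n/2$ is $r(\pi)$-small. Any irreducible $r$-small representation is irreducible on $\bar G$.
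\end{lemma}

\begin{proof}
A segment with more than $n/2$ terms consists of characters, which gives the first claim.

By Clifford theory, the restriction to $\bar G$ of an irreducible representation $\pi$ is semisimple of finite length, and it is irreducible unless $\pi\simeq\pi\otimes(\omega\circ\det)$ for some $\omega\neq1$ \cite{BK93,Tad92}. Such an $\omega$ satisfies $\omega^n=1$. If $\pi$ is $r$-small, its supercuspidal support contains $n-r$ distinct characters of the form $\chi\nu^i$, with $i$ real. It would then also contain the characters $\omega\chi\nu^i$, none of which is of that form. This is impossible, as $2(n-r)>n$.
\end{proof}

\subsection{Nilpotent orbits}

For a nilpotent conjugacy class $\Oo\subset\Mat_n(F)$, let $P_\Oo$ be a parabolic subgroup with Richardson class $\Oo$. The closure of $\Oo$ is then the union of the conjugates of the nilradical of $\mathrm{Lie}(P_\Oo)$. The following result is due to Howe \cite{How74} and M\oe glin--Waldspurger \cite[II.2]{MW87}; for this formulation, and for arbitrary characteristic, see \cite{HV24}.

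\begin{theorem}\label{thm:germ}
Let $\pi$ be an irreducible representation of $G$. There are integers $c_\Oo$ such that $\pi$ and the virtual representation $\sum c_\Oo\Ind_{P_\Oo}^G1$ have the same restriction to $K_m$ for all large $m$. There is a class $\Oo_\pi$ with $c_{\Oo_\pi}\neq0$ whose closure contains every $\Oo$ with $c_\Oo\neq0$. The sizes of its Jordan blocks are the orders of the successive highest derivatives of $\pi$.
\end{theorem}

Taking the highest derivative removes one term from each segment \cite[8.1]{Zel80}. Hence $\Oo_\pi$ has $\ell$ Jordan blocks, and consists of matrices of rank $r(\pi)$.

For $Y\in M$ and $m\geq1$, the formula
\[
\psi_{Y,m}(1+A)=\psi(\varpi^{-2m}\tr(YA))
\]
defines a character of $K_m/K_{2m}$.

\begin{lemma}\label{lem:occurs}
If $Y\in\Oo_\pi\cap M$, then $\pi$ contains $\psi_{Y,m}$ for all large $m$.
\end{lemma}

\begin{proof}
By Mackey's formula, $\Ind_{P_\Oo}^G1$ contains $\psi_{Y,m}$ if and only if this character is trivial on $K_m\cap P$ for some conjugate $P$ of $P_\Oo$. Taking annihilators, this says that $Y+\varpi^mM$ meets the closure of $\Oo$. For large $m$, the only class with $c_\Oo\neq0$ for which this happens is $\Oo_\pi$. Now apply Theorem \ref{thm:germ}.
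\end{proof}

\subsection{The support of a vector}\label{sec:support}

Put $k=\lfloor n/2\rfloor$ and $D=k(n-k)=\lfloor n^2/4\rfloor$. Let $U\subset\bar G$ be the group of matrices
\[
u(x)=\begin{pmatrix}1_k&x\\0&1_{n-k}\end{pmatrix},\qquad x\in\Mat_{k,n-k}(F).
\]
For $R\in\Z$, let $U_R$ be the compact subgroup on which $\varpi^Rx$ is integral. The characters of $U$ are $\psi_s(u(x))=\psi(\tr(sx))$, for $s\in\Mat_{n-k,k}(F)$. Writing $L=\Mat_{n-k,k}(\oo)$, the character $\psi_s$ is trivial on $U_R$ exactly when $s\in\varpi^RL$.

Let $w$ be a vector in a representation $\pi$ of $G$. Let $E_R(w)$ be the span of $\pi(U_R)w$, and let $S_R(w)$ be the set of characters $\eta$ of $U_R$ for which the $\eta$-isotypic component $w_\eta$ of $w$ is non-zero. These components form a basis of $E_R(w)$. Define
\[
\supp(w)=\{s\ :\ \psi_s|_{U_R}\in S_R(w)\text{ for all }R\}.
\]
The restriction map $S_{R+1}(w)\to S_R(w)$ is surjective, so every element of $S_R(w)$ is the restriction of $\psi_s$ for some $s\in\supp(w)$. If $w$ is fixed by $K_c$, then $\supp(w)\subset\varpi^{-c}L$.

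\begin{lemma}\label{lem:supp}
If $\pi$ is $r$-small, then every $s\in\supp(w)$ has rank at most $r$.
\end{lemma}

\begin{proof}
Fix $R$. The character $\eta=\psi_s|_{U_R}$ occurs in $(\chi\circ\det)\times\sigma$. Choose an $\eta$-eigenfunction $f$ in this induced representation, and $g\in G$ with $f(g)\neq0$.

The inducing parabolic is the stabilizer of $F^{n-r}$, and its unipotent elements which are trivial on $F^n/F^{n-r}$ act trivially in the inducing representation. Let $V'=F^k\cap g^{-1}F^{n-r}$, and let $U'$ be the group of those $u(x)$ for which the columns of $x$ lie in $V'$. Then $f(gu)=f(g)$ for $u\in U'$, so that $\eta$ is trivial on $U_R\cap U'$.

It follows that $\eta$ extends to a character $\psi_t$ of $U$ trivial on $U'$. The matrix $t$ annihilates $V'$, which has codimension at most $r$ in $F^k$. Thus $\rk t\leq r$ and $s-t\in\varpi^RL$. Letting $R\to\infty$ gives the result.
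\end{proof}

\begin{lemma}\label{lem:count}
Let $\pi\neq0$, let $r_0$ be the largest rank of a matrix in the support of a vector of $\pi$, and put $e=r_0(n-r_0)$. As $R\to\infty$:
\begin{enumerate}[(i)]
\item $|S_R(w)|\ll q^{eR}$ for every $w$;
\item $|S_R(w)|\gg q^{eR}$ for some $w$;
\item if $r_0<k$ and $s\neq0$, then $|S_R(w)\cap\psi_sS_R(w)|=o(q^{eR})$ for every $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a permutation of its columns, any matrix in $L$ of rank at most $r_0$ is a product $a\cdot(1_{r_0}\ b)$, with $a\in\Mat_{n-k,r_0}(\oo)$ and $b\in\Mat_{r_0,k-r_0}(\oo)$. These matrices are therefore covered by the images of finitely many polynomial maps $\Phi:\oo^e\to L$, each Zariski dense in the variety of matrices of rank at most $r_0$. If $w$ is fixed by $K_c$, every element of $S_R(w)$ comes from some $\varpi^{-c}\Phi(z)$, and is determined by $\Phi$ and the class of $z$ modulo $\varpi^{R+c}$. This proves (i).

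For (ii), choose $w$ whose support contains a matrix $s$ of rank $r_0$. The support is stable under the block diagonal matrices in $K_c$. So it contains a neighbourhood of $s$ in the manifold of matrices of rank $r_0$, which has dimension $e$. Such a neighbourhood meets $\gg q^{eR}$ cosets of $\varpi^RL$.

For (iii), enlarge $c$ so that $\varpi^cs\in L$. There is a matrix $t$ with $\rk t\leq r_0<\rk(t-\varpi^cs)$. Indeed, take $t=0$ if $\rk s>r_0$, and otherwise take $t$ of rank $r_0+1-\rk s$ in general position; here we use $s\neq0$ and $r_0<k$. Hence, for each $\Phi$, some minor of size $r_0+1$ of $\Phi(z)-\varpi^cs$ is a non-zero polynomial $Q(z)$. If the character given by $z$ lies in $\psi_sS_R(w)$, then $Q(z)\equiv0$ modulo $\varpi^{R+c}$. The proportion of classes $z$ satisfying this congruence tends to the measure of the zero set of $Q$ in $\oo^e$, which is $0$.
\end{proof}

\section{The main results}

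\subsection{Representations of large rank}

Our result in large rank rests on the following statement, in which no lattice appears.

\begin{theorem}\label{thm:indep}
Let $\pi$ be an irreducible representation of $G$ with $r(\pi)>n/2$. There exist $v\in\pi$ and a subset $C\subset G$, compact modulo the centre, with the following property: if $g_1,\dots,g_N\in G$ satisfy $g_i^{-1}g_j\notin C$ for all $i\neq j$, then the vectors $\pi(g_i)v$ are linearly independent.
\end{theorem}

The proof occupies section \ref{sec:proof}. We first deduce part (i) of the first theorem of the introduction.

\begin{corollary}
Let $\pi$ be as above, and let $\Gamma$ be a lattice in $\bar G$. Then $\pi$ contains a free $\C[\Gamma']$-module of rank two for some subgroup $\Gamma'$ of finite index, and $\pi|_\Gamma$ has infinite length.
\end{corollary}

\begin{proof}
As $n\geq3$, the group $\Gamma$ has property (T). So it is finitely generated and, being linear, residually finite. The set $\Gamma\cap C$ is finite, so there is a normal subgroup $\Gamma'$ of finite index with $\Gamma'\cap C\subset\{1\}$. Then $\C[\Gamma']v$ is free of rank one.

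By the Tits alternative, $\Gamma'$ contains a free group on two generators $a,b$. The augmentation ideal of this free group is free on $a-1$ and $b-1$, so these elements generate a free left ideal of rank two in $\C[\Gamma']$. Thus $\C[\Gamma']v$ contains the direct sum of two copies of itself, and has infinite length.

Finally, a simple $\C[\Gamma]$-module has finite length over $\C[\Gamma']$. Indeed, it is finitely generated over $\C[\Gamma']$, so has a maximal $\Gamma'$-submodule, and the finitely many $\Gamma$-translates of this submodule intersect in zero. Hence $\pi|_\Gamma$ cannot have finite length.
\end{proof}

\subsection{Representations of small rank}

Let $\Gamma$ be a lattice in $\bar G$, let $\pi$ be a representation of $G$, and let $W\subset\pi$ be a $\Gamma$-submodule. For $w\in\pi$ and $g\in\bar G$, the dimension of the image of $\pi(g)E_R(w)$ in $\pi/W$ depends only on $\Gamma g$. It is a bounded, locally constant function on $X$, and we denote its integral by $d_R(w,W)$.

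For a character $\eta$ of $U_R$, let $e_\eta$ be the orthogonal projection of $L^2(X)$ given by
\[
(e_\eta\phi)(x)=\int_{U_R}\phi(xu)\eta(u)^{-1}\,du.
\]
Here and below, $U_R$ has total mass $1$. The use of a Hilbert--Schmidt norm in the next proof is familiar from the uncertainty principle of Donoho and Stark \cite{DS89}.

\begin{proposition}\label{prop:HS}
Let $v\in W$ be fixed by $K_c$. Let $\phi$ be the characteristic function of the image of $K_c\cap\bar G$ in $X$, let $\kappa>0$ be its mean, and put $\phi_0=\phi-\kappa$. Then
\[
\kappa^2\,d_R(v,W)\leq\sum_{\eta,\eta'\in S_R(v)}\|e_{\eta/\eta'}\phi_0\|^2.
\]
\end{proposition}

\begin{proof}
Fix $g\in\bar G$, and let $\mathcal H\subset L^2(U_R)$ be the space with orthonormal basis $S_R(v)$. To a linear form $\lambda$ on $\pi/W$, attach the function
\[
f_\lambda(u)=\lambda(\pi(gu)v)=\sum_{\eta\in S_R(v)}\lambda(\pi(g)v_\eta)\,\eta(u).
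\]
These functions form a subspace of $\mathcal H$, whose dimension $d(g)$ is that of the image of $\pi(g)E_R(v)$ in $\pi/W$.

If $\phi(gu)\neq0$, then $gu\in\Gamma K_c$, so that $\pi(gu)v\in W$ and $f_\lambda(u)=0$. Let $T_g$ be the operator on $\mathcal H$ which multiplies by $u\mapsto\phi_0(gu)$ and then projects orthogonally to $\mathcal H$. We have just shown that $T_gf_\lambda=-\kappa f_\lambda$. Computing the Hilbert--Schmidt norm in the basis $S_R(v)$ gives
\[
\kappa^2d(g)\leq\|T_g\|_{\mathrm{HS}}^2=\sum_{\eta,\eta'\in S_R(v)}|(e_{\eta/\eta'}\phi_0)(g)|^2.
\]
It remains to integrate over $X$.
\end{proof}

\begin{theorem}
Let $\Gamma$ be a lattice in $\bar G$, and let $\pi$ be irreducible with $r(\pi)<\lfloor n/2\rfloor$. Then any two non-zero $\Gamma$-submodules of $\pi$ have non-zero intersection.
\end{theorem}

\begin{proof}
By the Howe--Moore theorem \cite{HM79}, the space $L^2_0(X)$ has no non-zero $U$-invariant vector. So $U$ acts ergodically on $X$, and has a dense orbit. After conjugating $\Gamma$, we may assume that $\Gamma U$, and hence also $U\Gamma$, is dense in $\bar G$.

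Let $r_0$ and $e$ be as in Lemma \ref{lem:count}. By Lemmas \ref{lem:small} and \ref{lem:supp}, we have $r_0<k$. We claim that, for any non-zero $\Gamma$-submodule $W$,
\begin{equation}\label{eq:small}
d_R(w,W)=o(q^{eR})\qquad\text{for all }w\in\pi.
\end{equation}
First take $v\in W$, with $\phi_0$ as in Proposition \ref{prop:HS}. Let $\mathfrak m$ be the spectral measure of $\phi_0$ for the action of $U$. This is a finite measure on $\Mat_{n-k,k}(F)$ with no mass at $0$, and $\|e_\eta\phi_0\|^2$ is the mass of $\{s:\psi_s|_{U_R}=\eta\}$. The proposition therefore reads
\[
\kappa^2\,d_R(v,W)\leq\int|S_R(v)\cap\psi_sS_R(v)|\,d\mathfrak m(s).
\]
By parts (i) and (iii) of Lemma \ref{lem:count} and dominated convergence, the right-hand side is $o(q^{eR})$.

The vectors satisfying \eqref{eq:small} form a subspace, since $E_R(w+w')\subset E_R(w)+E_R(w')$. This subspace is $U$-stable, since $E_R(\pi(u)w)=E_R(w)$ once $u\in U_R$. So, for $0\neq v\in W$, it contains $\pi(U\Gamma)v$, which equals $\pi(\bar G)v$ by density and smoothness. As $\pi$ is irreducible on $\bar G$, the claim follows.

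Now suppose that $W_1,W_2$ are non-zero $\Gamma$-submodules with $W_1\cap W_2=0$. Then $\pi$ embeds in $\pi/W_1\oplus\pi/W_2$, and so
\[
|S_R(w)|\leq d_R(w,W_1)+d_R(w,W_2)=o(q^{eR})
\]
for every $w$. This contradicts Lemma \ref{lem:count}(ii).
\end{proof}

To obtain irreducibility, we need a rate in the Howe--Moore theorem.

\begin{definition}
Let $0<\theta\leq1$. We say that $\Gamma$ has \emph{decay $\theta$} if, for each $\phi\in L^2_0(X)$ fixed by an open subgroup, the function $g\mapsto|\langle g\phi,\phi\rangle|$ on $\bar G$ is bounded by a multiple of $\Xi^\theta$.
\end{definition}

\begin{theorem}\label{thm:rigid}
Suppose that $\Gamma$ has decay $\theta$, and let $\pi$ be an $r$-small representation, where
\[
2r(n-r)<\theta\lfloor n^2/4\rfloor.
\]
Then every $\Gamma$-stable subspace of $\pi$ is $\bar G$-stable. In particular, if $\pi$ is irreducible then it is a simple $\C[\Gamma]$-module.
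\end{theorem}

\begin{proof}
For some $a>0$, the function $\Xi(u)(1+\log\|u\|)^{-a}$ is integrable on $U$ \cite[II.4.5]{Wal03}. Since $[U_R:U_0]=q^{DR}$, the mean of $\Xi$ over $U_R$ is $\ll R^aq^{-DR}$.

Let $W$ be a $\Gamma$-stable subspace, let $v\in W$, and let $\phi_0$ be as in Proposition \ref{prop:HS}. By Jensen's inequality, uniformly in $\eta$,
\[
\|e_\eta\phi_0\|^2\leq\int_{U_R}|\langle u\phi_0,\phi_0\rangle|\,du
\ll\Big(\int_{U_R}\Xi(u)\,du\Big)^\theta\ll R^aq^{-\theta DR}.
\]
By Lemmas \ref{lem:supp} and \ref{lem:count}(i), we have $|S_R(v)|\ll q^{r(n-r)R}$. Proposition \ref{prop:HS} now gives
\[
d_R(v,W)\ll R^aq^{(2r(n-r)-\theta D)R},
\]
which tends to $0$.

Since $v\in E_R(v)$, the number $d_R(v,W)$ is at least the measure of $\{\Gamma g:\pi(g)v\notin W\}$. This subset of $X$ is open and independent of $R$, so it must be empty. Thus $W$ is $\bar G$-stable. The last assertion follows from Lemma \ref{lem:small}.
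\end{proof}

\section{Proof of Theorem \ref{thm:indep}}\label{sec:proof}

Given a linear relation between translates of $v$, we will isolate an extreme term by projecting onto a character $\psi_{Y,m}$. For this we need $Y$ to be in general position with respect to the standard flag. The precise condition is an instance of Mumford's numerical criterion for stability \cite{MFK94}.

\subsection{Stable matrices}

Let $V$ be a subspace of $F^n$ of dimension $d$, and let $\rk_j(V)$ be the dimension of its projection to the first $j$ coordinates. Put
\[
\mu(V)=\sum_{j=1}^{n}\Big(\rk_j(V)-\frac{jd}{n}\Big).
\]
If the jumps of $j\mapsto\rk_j(V)$ are at $j_1<\dots<j_d$, then $V$ lies in a Schubert cell of codimension $c(V)=\sum_i(j_i-i)$. As $\sum_j\rk_j(V)=\sum_i(n+1-j_i)$, we find that
\begin{equation}\label{eq:mu}
\mu(V)=\tfrac12d(n-d)-c(V).
\end{equation}

\begin{definition}
A matrix $Y\in\Mat_n(F)$ is \emph{stable} if $\mu(V)>0$ for every $Y$-invariant subspace $V$ other than $0$ and $F^n$.
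\end{definition}

The subspaces with $\mu(V)\leq0$ form a compact subset of each Grassmannian, so the set of stable matrices is open.

\begin{lemma}\label{lem:stable}
Every nilpotent matrix $Y$ of rank greater than $n/2$ is conjugate to a stable matrix.
\end{lemma}

\begin{proof}
We work over an algebraic closure $\bar F$, and regard $\bar F^n$ as a module over a polynomial ring via $Y$. Let $l_i$ be the number of Jordan blocks of $Y$ of size at least $i$. Then $\sum l_i=n$ and $l_i\leq l_1<n/2$.

Let $V$ be a submodule of dimension $d$, with $0<d<n$, and put $d'=n-d$. Suppose that $V$ has $a_i$ Jordan blocks of size at least $i$. Then $b_i=l_i-a_i\geq0$, with $\sum a_i=d$ and $\sum b_i=d'$. The submodules isomorphic to $V$ form a family of dimension
\[
\dim\Hom(V,\bar F^n)-\dim\Aut(V)=\sum a_il_i-\sum a_i^2=\sum a_ib_i.
\]
By the Cauchy--Schwarz inequality, $n^2a_ib_i\leq(a_i+b_i)(b_id^2+a_id'^2)$. Summing over $i$,
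\[
\sum a_ib_i\leq\frac{l_1}{n^2}(d'd^2+dd'^2)=\frac{l_1}{n}dd'<\frac{dd'}{2}.
\]
There are finitely many isomorphism classes of submodules. So the variety of $Y$-invariant subspaces of dimension $d$ has dimension less than $dd'/2$.

By \eqref{eq:mu}, the locus $\mu\leq0$ has codimension at least $dd'/2$ in the Grassmannian. A general translate of the first variety therefore misses this locus \cite{Kle74}. Since $G$ is Zariski dense in $\GL_n(\bar F)$, some $g\in G$ achieves this for all $d$ at once, and then $gYg^{-1}$ is stable.
\end{proof}

\subsection{A boundedness lemma}

For $y\in G$, let $\beta_j(y)$ be the largest absolute value of a $j\times j$ minor taken from the first $j$ rows of $y$, and let $H_j(y)$ be the largest absolute value of any $j\times j$ minor. Put
\[
\beta(y)=\prod_{j=1}^n\beta_j(y)|\det y|^{-j/n},\qquad H(y)=\prod_{j=1}^nH_j(y)|\det y|^{-j/n}.
\]
Then $\beta$ is right $K$-invariant and $H$ is $K$-bi-invariant. Let $A^+$ be the set of diagonal matrices $a$ with $|a_1|\geq\dots\geq|a_n|$, so that $G=KA^+K$. For $a\in A^+$ we have $H_j(ay)\geq|a_1\cdots a_j|\beta_j(y)=H_j(a)\beta_j(y)$, whence
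\begin{equation}\label{eq:height}
H(ay)\geq H(a)\beta(y).
\end{equation}

\begin{lemma}\label{lem:bounded}
Let $\mathcal Y$ be a compact set of stable matrices. Then the set
\[
\Omega=\{y\in G\ :\ \beta(y)\leq1\text{ and }\mathcal Y\cap yMy^{-1}\neq\emptyset\}
\]
is relatively compact modulo the centre.
\end{lemma}

\begin{proof}
Suppose not. As $\Omega$ is right $K$-invariant, it contains a sequence of elements $y=ha$, with $h\in K$ and $a\in A^+$, along which some ratio $x_d=|a_d/a_{d+1}|\geq1$ is unbounded. For each term, choose $Y\in\mathcal Y\cap yMy^{-1}$. Passing to a subsequence, we may assume that $h\to h_\infty$, that $Y\to Y_\infty\in\mathcal Y$, and that each $x_d$ either is bounded or tends to infinity. Let $V_d$ be the span of the first $d$ columns of $h_\infty$.

Since $a^{-1}(h^{-1}Yh)a\in M$, the $(i,i')$ entry of $h^{-1}Yh$ has absolute value at most $x_d^{-1}$ whenever $i'\leq d<i$. So if $x_d\to\infty$, then $V_d$ is $Y_\infty$-invariant, and $\mu(V_d)>0$.

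Let $I_j$ be the set of pivot columns of the matrix formed by the first $j$ rows of $h_\infty$. Then $|I_j\cap\{1,\dots,d\}|=\rk_j(V_d)$ for all $d$. The corresponding minor of $h_\infty$ is non-zero, so the same minor of $h$ eventually has absolute value at least some $\epsilon>0$. Hence
\[
\beta_j(y)|\det y|^{-j/n}\geq\epsilon\,|\det a|^{-j/n}\prod_{i\in I_j}|a_i|=\epsilon\prod_{d=1}^{n-1}x_d^{\rk_j(V_d)-jd/n}.
\]
Multiplying over $j$ gives $\beta(y)\geq\epsilon^n\prod_dx_d^{\mu(V_d)}$. This tends to infinity, contradicting $\beta(y)\leq1$.
\end{proof}

\subsection{Conclusion}

By Lemma \ref{lem:stable}, there is a stable $Y\in\Oo_\pi$. After scaling, we may assume that $Y\in M$. Using Lemma \ref{lem:occurs}, choose $m$ so large that $\mathcal Y=Y+\varpi^mM$ consists of stable matrices and $\pi$ contains $\psi_{Y,m}$. Let $\Omega$ be as in Lemma \ref{lem:bounded}, and let $C$ be the closure of $K\Omega$.

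Let $e_Y$ be the projection of $\pi$ onto its $\psi_{Y,m}$-isotypic subspace. The finitely many maps $e_Y\pi(h)$, for $h\in K/K_{2m}$, are all non-zero on $\pi^{K_{2m}}$. So we may choose $v\in\pi^{K_{2m}}$ with $e_Y\pi(h)v\neq0$ for every $h\in K$.

Suppose that $\sum_ic_i\pi(g_i)v=0$ is a non-empty relation with all $c_i\neq0$. Number the terms so that $H(g_1)$ is maximal, and write $g_1=h'ah$, with $h,h'\in K$ and $a\in A^+$. Put $y_i=hg_1^{-1}g_i$, so that $g_i=h'ay_i$ and $y_1=h$. By \eqref{eq:height},
\[
H(g_1)\geq H(g_i)\geq H(g_1)\beta(y_i),
\]
and so $\beta(y_i)\leq1$ for all $i$.

We have $\sum_ic_i\,e_Y\pi(y_i)v=0$, and the first term is non-zero. Hence $e_Y\pi(y_i)v\neq0$ for some $i\neq1$. The vector $\pi(y_i)v$ is fixed by $y_iK_{2m}y_i^{-1}$, so $\psi_{Y,m}$ is trivial on
\[
K_m\cap y_iK_{2m}y_i^{-1}=1+(\varpi^mM\cap\varpi^{2m}y_iMy_i^{-1}).
\]
Taking annihilators, we find that $Y\in\varpi^mM+y_iMy_i^{-1}$. Thus $y_i\in\Omega$, and $g_1^{-1}g_i\in C$. This proves Theorem \ref{thm:indep}.\qed

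\section{Congruence lattices}\label{sec:cong}

\subsection{Lattices of division type}

Let $E$ be a global field with a place $\mathfrak p$ such that $E_{\mathfrak p}=F$. We consider $E$-groups $\mathbf G$ with $\mathbf G(E_{\mathfrak p})=G$ of the following two kinds.
\begin{enumerate}[(a)]
\item $E$ is a function field, and $\mathbf G$ is the multiplicative group of a central division algebra of degree $n$ which is split at $\mathfrak p$.
\item $E$ is totally real, and $\mathbf G$ is one of the definite unitary groups of \cite[\S3.3]{CHT08}, attached to a division algebra $B$ over a CM extension of $E$ with non-empty ramification set $S(B)$. The place $\mathfrak p$ splits in the CM extension and lies outside $S(B)$.
\end{enumerate}

\begin{definition}
A \emph{congruence lattice of division type} is a group of the form
\[
\Gamma=\{\gamma\in\mathbf G(E)\ :\ \gamma\in K^{\mathfrak p},\ \gamma_{\mathfrak p}\in\bar G\},
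\]
where $K^{\mathfrak p}$ is a compact open subgroup of the adelic points of $\mathbf G$ away from $\mathfrak p$.
\end{definition}

Since the derived group of $\mathbf G$ is anisotropic, $\Gamma$ is a cocompact lattice in $\bar G$. We require three known results.
\begin{enumerate}[(1)]
\item The component at $\mathfrak p$ of a unitary automorphic representation of $\mathbf G$ is a local component of a discrete automorphic representation of $\GL_n$. In case (a) this is the Jacquet--Langlands correspondence of \cite{BR17}. In case (b) it is Clozel--Labesse base change followed by the Jacquet--Langlands correspondence; see \cite[\S3.3]{CHT08}.
\item Such a local component is a subquotient of $\tau\nu^{(m-1)/2}\times\dots\times\tau\nu^{(1-m)/2}$, where $n=dm$ and $\tau$ is a local component of a unitary cuspidal representation of $\GL_d$. It is one-dimensional if $d=1$ \cite{MW89}.
\item Being generic and unitary, $\tau$ is induced from a tempered representation twisted by real exponents of absolute value less than $1/2$ \cite{Tad86}.
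\end{enumerate}
The use of (1) and (2) to control the spectrum of a lattice follows the construction of Ramanujan complexes in \cite{LSV05}.

\begin{proposition}\label{prop:decay}
If $n\geq5$, then a congruence lattice of division type has decay $\frac12-\frac2n$.
\end{proposition}

\begin{proof}
Let $\tilde X=\mathbf G(E)\backslash\mathbf G(\mathbb A_E)/K^{\mathfrak p}$; in case (a), divide further by the central subgroup $\varpi^\Z$ of $G$. Then $\tilde X$ is compact, and $X$ embeds in it as a closed subset. Restriction $C^\infty(\tilde X)\to C^\infty(X)$ is surjective and $\bar G$-equivariant, and its source is a direct sum of irreducible representations of $G$. So a smooth vector of $L^2_0(X)$ lies in a finite sum of direct summands of representations $\Pi|_{\bar G}$, with each $\Pi$ as in (2) and $d\geq2$. It suffices to bound the matrix coefficients of such a $\Pi$.

By (2) and (3), $\Pi$ is a subquotient of a representation induced from a tempered one twisted by an exponent $\lambda\in\R^n$. Up to order, $\lambda=\lambda'+\lambda''$, where $\lambda'$ lists each of $\frac{m-1}2,\dots,\frac{1-m}2$ exactly $d$ times, $|\lambda_i''|<\frac12$ and $\sum\lambda_i''=0$. The sum of the $j$ largest coordinates of $\lambda'$ is $j(n-j)/2d$ when $d$ divides $j$, and at most this in general, by concavity. So the sum of any $j$ coordinates of $\lambda$ is at most
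\[
\frac{j(n-j)}{2d}+\frac{\min(j,n-j)}2\leq b\,\frac{j(n-j)}2,\qquad b=\frac12+\frac2n.
\]
This says that $\lambda$ lies in the convex hull of the permutations of $b\rho$, where $\rho=(\frac{n-1}2,\dots,\frac{1-n}2)$.

Let $\Xi_\lambda$ be the spherical function of $\nu^{\lambda_1}\times\dots\times\nu^{\lambda_n}$, so that $\Xi_0=\Xi$ and $\Xi_\rho=1$. A coefficient of the induced representation is an integral over $K$ of twisted tempered coefficients of a Levi subgroup. Bounding the latter by the Harish-Chandra function of that Levi subgroup shows that every coefficient of $\Pi$ is bounded by a multiple of $\Xi_\lambda$. For fixed $g$, the function $\lambda\mapsto\Xi_\lambda(g)$ is invariant under permutations, and it is log-convex by H\"older's inequality. Therefore $\Xi_\lambda\leq\Xi_{b\rho}\leq\Xi^{1-b}$.
\end{proof}

\subsection{Irreducibility}

We can now prove the second theorem of the introduction.

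\begin{theorem}\label{thm:irred}
Let $\Gamma$ be a congruence lattice of division type, and let $1\leq r\leq n/20$. Then every $\Gamma$-stable subspace of an $r$-small representation is $\bar G$-stable. Every irreducible representation $\pi$ of $G$ with $r(\pi)\leq n/20$ is a simple $\C[\Gamma]$-module.
\end{theorem}

\begin{proof}
As $n\geq20$, Proposition \ref{prop:decay} gives decay $\theta\geq2/5$. Then
\[
2r(n-r)\leq\frac{19n^2}{200}<\frac{n^2-1}{10}\leq\theta\lfloor n^2/4\rfloor,
\]
and so Theorem \ref{thm:rigid} applies. The second assertion follows by Lemma \ref{lem:small}, representations of rank $0$ being one-dimensional.
\end{proof}

\begin{remark}
In case (a), suppose that $n$ is prime. Then $d=n$ in the proof of Proposition \ref{prop:decay}, and $\tau$ is tempered by \cite{Laf02}. So $\Gamma$ has decay $1$, and Theorem \ref{thm:rigid} gives the same conclusions whenever $r<n/7$.
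\end{remark}

\begin{corollary}
Let $n\geq20$, let $\Gamma$ be a congruence lattice of division type, and let $\mathbb P$ be the projective space of hyperplanes in $F^n$. If $A$ is a non-empty proper compact open subset of $\mathbb P$, then the characteristic functions of the sets $\gamma A$, for $\gamma\in\Gamma$, span $C^\infty(\mathbb P)$.
\end{corollary}

\begin{proof}
The representation $C^\infty(\mathbb P)$ is $1$-small, so the span $W$ is $\bar G$-stable by Theorem \ref{thm:irred}. Averaging over $K\cap\bar G$ shows that $W$ contains the constants. The quotient $C^\infty(\mathbb P)/\C$ is irreducible under $G$ \cite{Zel80}, and so under $\bar G$ by Lemma \ref{lem:small}. As $W$ contains a non-constant function, it is the whole space.
\end{proof}

\end{document}
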